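\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\hG}{\widehat G}
\newcommand{\G}{{\rm G}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Log}{\mathcal Log}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Grassmannian Polylogarithms of Arbitrary Weight}
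\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}. Goncharov and Zhao showed that the Grassmannian trilogarithm, defined by integration over projective spaces, differs from a Lie-motivic cocycle by the coboundary of a product of logarithms. They predicted a similar picture in every weight.

We prove this prediction. For every $n$ and every field we write down a homomorphism from the weight $n$ bi-Grassmannian complex to the cochain complex of the motivic Lie algebra. We compute all Grassmannian forms of weight $n$ and show that they differ from the regulator of this homomorphism by the coboundary of an explicit chain of motivic origin. The correction is unavoidable for $n\ge3$, and so are the upper rows of the bi-Grassmannian for $n\ge4$.

\section{Introduction}

\subsection{The Grassmannian $n$-logarithm}
Fix $n\ge2$. For $p,q\ge1$ put $m=p+q-1$. A point of the generic Grassmannian $\hG_p^q$ is a configuration $l=(l_0,\dots,l_m)$ of linear forms on a $p$-dimensional space $W$, any $p$ of which are independent. For a set $J$ of $p$ indices, $\Delta_J$ is the corresponding minor. We put $f_i=l_i/l_0$. Restricting the other forms to $\ker l_i$, and forgetting $l_i$, are the face maps
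$$a_i:\hG_p^q\to\hG_{p-1}^q,\qquad b_i:\hG_p^q\to\hG_p^{q-1}.$$

Let $Y$ be a connected smooth variety over a field $F$, for example ${\rm Spec}\,F$. The weight $n$ {\it bi-Grassmannian complex} $B(Y)$ of \cite{G1} is the $\Q$-vector space with basis $[l]$, where $l:Y\to\hG_p^q$, $p\ge1$, $q\ge n$. Its differential is
$$\partial[l]=\sum_{i=0}^m(-1)^i\big([a_il]+[b_il]\big),$$
the terms outside this range being omitted. The row $q=n$ is the Grassmannian complex. A family of forms on the complex Grassmannians is the same thing as a map from $B(Y)$ to the smooth forms $\cA^*(Y)$, natural in the complex variety $Y$.

Write $\Alt_m$ for the signed sum over the permutations of $m$ arguments, and $\pi_n$ for the projection of $\C$ onto $\R(n-1)$. By \cite[Prop.~2.1]{GZ}, Goncharov's form $r_m$ is
\begin{equation}\label{rm}
r_m(f_1,\dots,f_m)=\frac{(-1)^m}{m!}\Alt_m\sum_{s=1}^m\log|f_s|\bigwedge_{j<s}d\log f_j\wedge\bigwedge_{j>s}d\log\bar f_j .
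\end{equation}
The {\it Grassmannian $n$-logarithm} of \cite{G3}, whose existence was conjectured in \cite{BMS}, consists of the $(n-p)$-forms
$$\cL^\G_{n-p;n}=(2\pi i)^{1-p}\int_{\PP(W)}r_m(f_1,\dots,f_m)\quad\text{on }\hG_p^n(\C),\qquad 1\le p\le n .$$
Let $\cL^\G$ be this family, extended by zero to the other Grassmannians. The function $\cL^\G_{0;n}$ is denoted by $\cL^\G_n$.

\subsection{The motivic Lie coalgebra and its regulator}\label{lie}
Consider the triangulated category generated by the $\Q(j)$ inside the rational Voevodsky motives over $Y$. Levine's weight truncation \cite[\S1]{Le} requires no vanishing conjecture. It attaches to an object $V$ the multiplicity spaces $\gr^i_jV$ of $\Q(j)[-i]$, and the functor $\gr$ is cohomological and respects tensor products. The natural transformations $\gr^i_j\to\gr^i_{j+w}$, $w\ge1$, which commute with shifts and obey the Leibniz rule form a graded pro-Lie algebra. Let $\fL(Y)=\oplus_w\fL_w(Y)$ be the dual Lie coalgebra, and $(\Lambda^*\fL(Y),\delta)$ its cochain complex. When the Beilinson--Soul\'e vanishing holds, as it does for number fields, this is the usual Lie coalgebra of mixed Tate motives. The action on $\gr V$ is a matrix $\Omega_V$ with entries in $\fL(Y)$, and $\delta\Omega_V+\Omega_V^2=0$. The Kummer motive of a unit $f$ gives an element of $\fL_1(Y)$, which we also call $f$.

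For $F=\C$, admissible variations of $\Q$-Hodge--Tate structures give in the same way a Lie coalgebra $\fL^{\mathcal H}(Y)$. The Hodge realization, which commutes with the six operations \cite{T}, induces a map $\fL(Y)\to\fL^{\mathcal H}(Y)$. The Hodge filtration of such a variation $V$ splits the weight filtration, and so identifies its holomorphic bundle with $\mathcal O_Y\otimes\gr V$. The connection becomes $d+\Gamma$, where $\Gamma$ is logarithmic and raises $j$ by one. Complex conjugation becomes $v\mapsto P\varepsilon\bar v$, where $\varepsilon=(-1)^j$ and $P$ is unipotent. Since conjugation is a flat involution,
\begin{equation}\label{P}
dP+\Gamma P+P\bar\Gamma=0,\qquad \bar P=\varepsilon P^{-1}\varepsilon .
\end{equation}
For the Kummer variation the off-diagonal entries of $\Gamma$ and $P$ are $d\log f$ and $-2\log|f|$. Up to normalization, the entries of $\log P$ are the {\it Lie periods} of \cite{BD}.

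Regulator maps on complexes were studied in \cite{G5,Lv}. We use the Chern--Simons transgression along the path $P^t$. On $Y\times[0,1]$ put
\begin{equation}\label{Theta}
d+\Theta=P^{-t}(d+\Gamma)P^t,\qquad\text{so that}\quad\Theta|_{t=0}=\Gamma,\quad\Theta|_{t=1}=-\bar\Gamma .
\end{equation}
This connection is flat, natural in $V$ and compatible with tensor products. Hence $\Omega_V\mapsto\Theta$ defines a map of differential graded algebras $\theta:\Lambda^*\fL^{\mathcal H}(Y)\to\cA^*(Y\times[0,1])$. We integrate with $dt$ written on the left, and define the {\it regulator} by
\begin{equation}\label{reg}
r=\frac{(-1)^{n-j}}2\int_0^1\theta\qquad\text{on the weight $n$ part of }\Lambda^j\fL^{\mathcal H}(Y).
\end{equation}
By Stokes' formula $dr=r\delta$ for $j<n$. By \eqref{P}, $\varepsilon\bar\Theta\varepsilon$ is the pull-back of $\Theta$ under $t\mapsto1-t$, so $r$ is $\R(n-1)$-valued. For $j=1$ it is the Lie period. For $j=n$ Euler's beta integral shows that $r(f_1\wedge\dots\wedge f_n)=r_n(f_1,\dots,f_n)$.

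\subsection{The comparison problem}
The main theorem of \cite{GZ} states that
\begin{equation}\label{gz}
\cL^\G_3=L^\G_3-\tfrac19\Alt_6\big(\log|\Delta_{012}|\log|\Delta_{123}|\log|\Delta_{234}|\big),
\end{equation}
where $L_3^\G$ is the Lie-motivic trilogarithm of \cite{G2}. It is deduced there from a comparison of two cocycles. In \cite[\S1.6]{GZ} Goncharov and Zhao predict that in every weight there are
\begin{enumerate}
\item an explicit homomorphism $\LL_n$ from the Grassmannian complex of an arbitrary field to the cochain complex of its motivic Lie algebra, which extends to the bi-Grassmannian complex;
\item a chain $C_n$ of motivic origin whose coboundary is $\cL^\G-r\circ\LL_n$.
\end{enumerate}

Explicit homomorphisms of this kind were constructed for $n\le4$ in \cite{G2,G4,GR}. In higher weight the closest work concerns the function on $\hG_n^n$. Goncharov \cite{G6} defined a multivalued Grassmannian $n$-logarithm and found its symbol, and Charlton, Gangl and Radchenko \cite{CGR} expressed it through iterated integrals. Kupers, Rudenko and Sierra \cite{KRS} proved that its real period represents a nonzero multiple of the Borel class. They also mapped rank-graded pieces of $K$-theory to the cohomology of a polylogarithmic Lie coalgebra. Rojas \cite{R} identified $\cL^\G_n$ with an integral of the Borel form, and lists its relation to the function of \cite{G6} as open.

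\subsection{Main result: the comparison in all weights}
We prove both predictions.

\begin{thm}\label{T1}
For every $n\ge2$ and every $Y$, over any field, formula \eqref{Ln} below defines a map
$$\LL_n:B(Y)\longrightarrow\big(\Lambda^*\fL(Y)\big)_{(n)},\qquad \LL_n[l]\in\Lambda^{2n-m}\fL(Y),$$
such that $\delta\LL_n=\LL_n\partial$. It is natural in $Y$ and skew-symmetric in $l_0,\dots,l_m$. On $\hG_1^n$ it equals $f_1\wedge\dots\wedge f_n$.
\end{thm}

Over $\C$ we put $L^\G=r\circ\LL_n$, and write $L^\G_n$ for its component on $\hG_n^n$. We say that a form on $\hG_p^q(\C)$ is {\it of motivic origin} if it is the image of an element of
$$\big(S^*\fL\otimes\Lambda^*\fL_1\otimes\Lambda^*\fL_1\big)_{(n)},\qquad \fL=\fL(\hG_p^q/\Q),$$
under the map given on the three factors by the Lie period, $d\log f$ and $d\log\bar f$. The chain $C_3$ of \cite{GZ} is of this kind, and comes from $S^3\fL_1$.

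\begin{thm}\label{T2}
For every $n\ge2$ one has, on the whole bi-Grassmannian,
$$\cL^\G-L^\G=dC_n+C_n\circ\partial ,$$
where $C_n$ is the family of $\R(n-1)$-valued $(2n-2-m)$-forms of motivic origin given by \eqref{Cn} below.
\end{thm}

The right hand side is the coboundary of the $(2n-1)$-chain $C_n$ in the total Deligne complex. On the way we obtain a closed formula for each of the forms $\cL^\G_{k;n}$ (Theorem~\ref{forms}).

All formulas are built from a single motive $H$, the top cohomology of the complement of the hyperplanes $l_i=0$ in $\PP(W)$ with coefficients in the logarithm sheaf. The main point is that the endomorphisms of $\gr H$ of positive degree which respect residues have a Koszul resolution, and that both kinds of face maps act on it.

\subsection{The two constructions are different}
Let $P$ be the matrix \eqref{P} of $H$ on $\hG_n^n$, and let $\gamma$ be the rational linear functional \eqref{gamma}. Part a) of the next theorem is \eqref{gz} in weight $n$. Part b) answers question c) of \cite[\S1.4]{GZ} in all weights.

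\begin{thm}\label{T3}
a) One has $L_n^\G=\frac12\gamma(\log P)$ and
$$\cL_n^\G=L_n^\G+\frac12\sum_{j\ge1}\frac{\gamma\big((\log P)^{2j+1}\big)}{(2j+1)!}.$$

b) For $n\ge3$ the function $\cL_n^\G$ is not the Lie period of an element of $\fL_n^{\mathcal H}(Y)\otimes\C$ for any nonempty Zariski open $Y\subset\hG_n^n$.
\end{thm}

The forms $\cL^\G_{k;n}$ satisfy the dual functional equation $\sum_j(-1)^jb_j^*\cL^\G_{k;n}=0$, see \cite{G3}. It was expected in \cite[\S1.4]{GZ} that a Lie-motivic construction violates it for $n\ge4$. We prove this at the level of cochains, that is, before the regulator is applied.

\begin{thm}\label{T4}
Let $n\ge4$, and let $\varphi\in\big(\Lambda^{n-1}\fL^{\mathcal H}(\hG_2^n)\big)_{(n)}$ satisfy $\delta\varphi=\sum_i(-1)^ia_i^*(f_1\wedge\dots\wedge f_n)$. Then $\sum_j(-1)^jb_j^*\varphi\ne0$. In particular, no map with the properties listed in Theorem~\ref{T1} vanishes on all rows $q>n$.
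\end{thm}

\section{Some properties of a Koszul complex}

\subsection{The module $H$}
From now on $q\ge2$ and $S=\{0,\dots,m\}$. Put $R=\Q[\alpha_0,\dots,\alpha_m]/(\sum\alpha_i)$ and $\alpha^I=\prod_{i\in I}\alpha_i$. The $\alpha_i$ are pairwise non-proportional primes of the polynomial ring $R$. Let $\Lambda$ be the exterior algebra on $e_0,\dots,e_m$. Put $\iota_i=\partial/\partial e_i$, $\iota=\sum\iota_i$ and $A=\ker\iota={\rm im}\,\iota$. The space $A^a$ is spanned by the elements
$$\omega_T=\iota(e_{i_0}\cdots e_{i_a})=(e_{i_1}-e_{i_0})\cdots(e_{i_a}-e_{i_{a-1}}),\qquad T=(i_0,\dots,i_a).$$
The element $\alpha=\sum\alpha_ie_i$ lies in $A^1\otimes R$, and $\omega_T\,\alpha=\sum_i\alpha_i\,\omega_{(T,i)}$. Put
$$H=(A^{p-1}\otimes R)\,/\,\alpha\,(A^{p-2}\otimes R).$$

Given $i$, let $H'$ and $H''$ be the modules built on the set $S-i$ with the parameters $(p-1,q)$ and $(p,q-1)$; here $H'=0$ if $p=1$. Applying $\iota_i$ and setting $\alpha_i=0$ we get the residue $\res_i:H\to H'$. For nonempty $T\subset S$, let $H_T\subset H$ be the common kernel of the $\res_i$ with $i\notin T$. Let $\Lambda_T\subset\Lambda\otimes R$ be the $R$-module with basis $\alpha^{I\setminus T}e_I$, and put $A_T=\Lambda_T\cap\ker\iota$. Finally, define a bilinear form on $\Lambda\otimes R$ by
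$$\langle e_I,e_J\rangle=\delta_{IJ}/\alpha^I .$$
On $A^{p-1}$ this is the intersection form of twisted cohomology, see \cite{SV,CM}.

\begin{lem}\label{H}
a) The sequence $0\to A_T^0\xrightarrow{\alpha}\cdots\xrightarrow{\alpha}A_T^{p-1}\to H_T\to0$ is exact.

b) The sequence $0\to H''\to H/\alpha_iH\xrightarrow{\res_i}H'\to0$ is exact.

c) The form descends to $H$ and is nondegenerate over the fraction field of $R$. One has
$$\alpha^{T\cap T'}\langle H_T,H_{T'}\rangle\subset R,\qquad \big(\alpha_i\langle f,g\rangle\big)|_{\alpha_i=0}=\langle\res_if,\res_ig\rangle .$$
If $f,g\in H_{S-i}$, then $\langle f,g\rangle|_{\alpha_i=0}$ is the pairing of their classes in $H''$.
\end{lem}

\begin{proof}
a) Take $j\in T$. Then $A_T$ is the exterior algebra over $R$ on the elements $e_i-e_j$ $(i\in T-j)$ and $\alpha_i(e_i-e_j)$ $(i\notin T)$. So $(A_T,\alpha)$ is the Koszul complex of a sequence which either contains $1$ or is regular. It is therefore exact in degrees $<m$, in particular in degrees $\le p$. Taking $T=S$ we see that $f\mapsto\alpha f$ is injective on $H$, and likewise on $H'$. Since $\iota_i(\alpha f)\equiv-\alpha\,\iota_if$ modulo $\alpha_i$, we have $\res_if=0$ if and only if $\alpha_i$ divides $\iota_i(\alpha f)$. Thus $f\in H_T$ if and only if $\alpha f\in A_T^p$, and a) follows from the exactness of $(A_T,\alpha)$.

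b) Modulo $\alpha_i$, the map $\iota_i$ sends the complex $(A^{\le p-1}\otimes R,\alpha)$ onto the complex defining $H'$, and its kernel is the complex defining $H''$. By a) the quotient complex is exact below its top degree. Now use the long exact sequence.

c) Multiplication by $\alpha$ is adjoint to $\iota$. Hence over the fraction field the orthogonal complement of $\ker\iota$ is the image of $\alpha$. This gives the first assertion, because $\alpha$ is injective on $H$. For the others, use a) to choose representatives in $A_T^{p-1}$ and $A_{T'}^{p-1}$, and look at the sum $\sum_If_Ig_I/\alpha^I$.
\end{proof}

\subsection{The complex $K$}
\begin{defn}
For $k\ge0$, $K_k$ is the space of $R$-linear maps $v:A^{p-1+k}\otimes R\to H$ such that $v(\omega_T)\in H_T$ for all $T$. For $k=0$ we also require that $v$ factor through $H$. The differential $Q:K_k\to K_{k-1}$ is $(Qv)(\omega)=v(\omega\alpha)$.
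\end{defn}

The differential is well defined since $\alpha_iH_{T\cup i}\subset H_T$. We say that $v\in K_k$ has {\it weight} $w$ if its values on $A$ have degree $w-k$ in the $\alpha_i$. Let $K^+$ be the part of positive weight, and let $\one\in K_0$ be the identity of $H$.

Define the face maps on $K$ by
$$(a_iv)(\iota_i\omega)=\res_iv(\omega),\qquad (b_iv)(\omega)=v(\omega)\bmod\alpha_i\quad\text{for }\omega\in\ker\iota_i .$$
The first is well defined because $\res_iv$ vanishes on $\ker\iota_i$. For the same reason the second takes values in $H''$, by Lemma~\ref{H}b). These maps preserve the weight and commute with $Q$ and with each other. After renumbering $S-i$ they satisfy the simplicial identities. If $z\in K_0$, then $\res_i\circ z=(a_iz)\circ\res_i$, so $z$ preserves every $H_T$. Thus $K_0$ is an algebra. It acts on $K$ by composition, compatibly with $Q$ and the faces.

\begin{prop}\label{acyclic}
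The complex $(K^+,Q)$ is acyclic.
\end{prop}

\begin{proof}
For $p=1$ we have $H=R$, and $K$ is the Koszul resolution of $\Q$. Let $p\ge2$. Call a {\it system} a family of submodules $\cF_T\subset\cF_S$, $T\ne\emptyset$, such that $\alpha_i\cF_{T\cup i}\subset\cF_T\subset\cF_{T\cup i}$. Let $C_a(\cF)$, $a\ge0$, be the space of skew-symmetric functions $v(i_0,\dots,i_a)\in\cF_{\{i_0,\dots,i_a\}}$. It carries the \v Cech differential $\check d$, and for $a\ge1$ the differential $(Qv)(T)=\sum_i\alpha_iv(T,i)$. They commute on $C_a$ for $a\ge1$, since $\sum\alpha_i=0$. Write $\check{\rm H}^a(\cF)$ and ${\rm H}_a(\cF)$ for their homology groups.

The system $\Lambda^k$ is the direct sum of the systems $\alpha^{I\setminus T}R$ with $|I|=k$. For such a system the \v Cech complex is a cone with respect to any index $j\notin I$. The $Q$-complex is a cone with respect to any $j\in I$. If $I=\emptyset$, it is the Koszul complex of $\alpha_0,\dots,\alpha_m$ on $R$ with the last term removed. The only higher homology of that Koszul complex is the line spanned by the relation $\sum\alpha_i=0$, which lies in $C_0$. So for $k\le m$ and $a\ge1$ we have ${\rm H}_a(\Lambda^k)=\check{\rm H}^a(\Lambda^k)=0$. The exact sequences $0\to A^k_T\to\Lambda^k_T\xrightarrow{\iota}A^{k-1}_T\to0$ give by induction
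$${\rm H}_a(A^k)=0\quad(a\ge1),\qquad\check{\rm H}^a(A^k)=0\quad(a>k).$$

Now use the resolution of Lemma~\ref{H}a). Its connecting maps show that
\begin{equation}\label{van}
{\rm H}_a(H)=\check{\rm H}^a(H)=0\qquad(a\ge p).
\end{equation}
They also embed ${\rm H}_{p-1}(H)$, preserving the degree in the $\alpha_i$, into the kernel of ${\rm H}_0(A^0)\to{\rm H}_0(A^1)$. The map $v\mapsto\sum\alpha_iv(i)$ is well defined on ${\rm H}_0$ of any system, and $A^0_S\to A^1_S$ is injective. So an element of this kernel satisfies $\sum\alpha_iv(i)=0$, and its class is a rational multiple of the relation $\sum\alpha_i=0$. Hence ${\rm H}_{p-1}(H)$ is concentrated in degree zero.

For $k\ge1$ the space $K_k$ is the kernel of $\check d$ on $C_{p-1+k}(H)$, and $K_0$ is the common kernel of $\check d$ and $Q$ on $C_{p-1}(H)$. Let $v\in K_k^+$ and $Qv=0$. We show that $v\in QK_{k+1}$, by descending induction on $k$. By the above, $v=Qu$ for some $u\in C_{p+k}(H)$. Then $\check du\in K^+_{k+2}$ and $Q\check du=0$, so $\check du=Qz$ with $z\in K_{k+3}$. By \eqref{van}, $z=\check dy$. Now $u-Qy\in K_{k+1}$ and $Q(u-Qy)=v$.
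\end{proof}

The monomial basis of $\Q[\alpha_0,\dots,\alpha_m]\otimes\Lambda$ induces a positive definite rational scalar product on each weight component of $K$. Put
\begin{equation}\label{h}
h=Q^*(QQ^*+Q^*Q)^{-1}\ \text{ on }K^+,\qquad h=0\ \text{ in weight }0 .
\end{equation}
Then $h^2=0$, $Qh+hQ=1$ on $K^+$, and $h$ commutes with the permutations of $S$.

\subsection{A pairing on $K$}
For $G\in R$ put $D_sG=(\partial G/\partial\alpha_s-\partial G/\partial\alpha_{s-1})(0)$. Write $[a,b]$ for the sequence $(a,\dots,b)$. Let $q=n$, $u\in K_j$ and $v\in K_k$, where $j+k=n-p$. With $s=p+j$, put
\begin{equation}\label{beta}
\beta(u,v)=\frac1{(m+1)!}\Alt_{m+1}D_s\big\langle u(\omega_{[0,s-1]}),\,v(\omega_{[s,m]})\big\rangle .
\end{equation}
The alternation acts on the indices in $D_s$ and in the two $\omega$'s. The bracket is a polynomial by Lemma~\ref{H}c). Note that $\beta(u,v)=0$ unless the weights of $u$ and $v$ add up to $n$. For $(p,q)=(1,n)$ and $v\in K_n$ put $\tau(v)=v(\omega_S)|_{\alpha=0}$, and put $\tau(v)=0$ in all other cases.

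\begin{lem}\label{betalem}
Let $u\in K_j$ and $v\in K_k$.

a) Let $q=n$ and $j+k=n-p+1$. Then
$$\beta(Qu,v)+(-1)^{p-1+k}\beta(u,Qv)=\begin{cases}\sum_i(-1)^i\beta(a_iu,a_iv)&\text{if }p\ge2,\\
-u(1)|_{\alpha=0}\,\tau(v)&\text{if }p=1,\ j=0,\\
0&\text{if }p=1,\ j>0,\ v\in K^+.\end{cases}$$

b) Let $q=n+1$ and $j+k=n-p$. Then $\sum_i(-1)^i\beta(b_iu,b_iv)=0$.
\end{lem}

\begin{proof}
Normalized alternation commutes with $Q$ and with alternating sums of faces. So it suffices to treat the expression \eqref{beta} before alternation. Write $\{T,T'\}=\langle u(\omega_T),v(\omega_{T'})\rangle$.

a) Put $s=p-1+j$, so that $m-s=p-1+k$. Consider the polynomials
$$G_i=\alpha_i\{([0,s-1],i),[s,m]\}\quad(i\ge s),\qquad G_i=\alpha_i\{[0,s],(i,[s+1,m])\}\quad(i\le s).$$
The left hand side is $\sum_{i\ge s}D_sG_i+\sum_{i\le s}D_{s+1}G_i$. If $i$ stands at the place $c$ of $T$, counted from $0$, then $\iota_i\omega_T=(-1)^{c+1}\omega_{T-i}$. Let $p\ge2$. By Lemma~\ref{H}c), $(-1)^iG_i|_{\alpha_i=0}$ is the bracket which defines $\beta(a_iu,a_iv)$. The derivative to be applied to it is $D_s$ for $i>s$, $D_{s+1}$ for $i<s$, and $D_s+D_{s+1}$ for $i=s$. This proves the first case.

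If $p=1$, all brackets are polynomials. So only $i=s$ contributes, and $D_sG_s=-D_{s+1}G_s$ is the constant term of $\{[0,s],[s,m]\}$. The two terms cancel for $0<s<m$. For $s=0$ only the second is present. For $s=m$ only the first is present, and it vanishes when $v\in K_0^+$.

b) Put $s=p+j$. Splitting the term $i=s$ in the same way, we write the sum as
$$D_{s+1}\sum_{i\le s}(-1)^i\{[0,s]-i,[s+1,m]\}+D_s\sum_{i\ge s}(-1)^i\{[0,s-1],[s,m]-i\}.$$
Both parts vanish since $\iota^2=0$.
\end{proof}

\section{Computation of the Grassmannian forms}

Let $l:Y\to\hG_p^q$, and let $\pi:U\to Y$ be the complement of the hyperplanes $l_i=0$ in the bundle $\PP(W)$. The substitution $e_i-e_j\mapsto d\log(l_i/l_j)$ turns $\omega\in A$ into a form $\omega(l)$ on $U$. By the Brieskorn--Orlik--Solomon theorem \cite{OT}, the cohomology ring of a complex fiber of $\pi$ is $A^{\le p-1}$. Since logarithmic forms inject into cohomology \cite{D}, $A^{\le p-1}\otimes\C$ is also the space of all logarithmic forms on the fiber.

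\subsection{The key formula}
In this subsection $F=\C$. For $\omega\in A^{p-1+k}$ put
$$\xi_k(\omega)=\sum_{|I|=p-1}(\iota_I\omega)\big|_{e_j=d\log\Delta_{I\cup j}}\otimes e_I,$$
where $\iota_I$ is the product of the $\iota_i$, $i\in I$, ordered so that $\iota_Ie_I=1$. Put also
\begin{equation}\label{Gamma}
\Gamma=\sum_{|J|=p}d\log\Delta_J\otimes\Gamma_J,\qquad\Gamma_Jf=\alpha^J\langle\omega_J,f\rangle\,\omega_J .
\end{equation}
The operators $\Gamma_J\in K_0$ have weight one and are self-adjoint. The connection $d+\Gamma$ is Aomoto's, see \cite{AK}. The case $k=1$ of part a) below is \cite[Prop.~3.1]{GZ}.

\begin{prop}\label{key}
a) One can write $\xi_k(\omega)=\sum_a\eta_a\otimes\omega_a$ with $\omega_a\in A^{p-1}$. Then $\omega(l)\equiv\sum_a\omega_a(l)\wedge\eta_a$ modulo the ideal generated by the holomorphic $(k+1)$-forms on $Y$.

b) The element $\xi_k$ lies in $\cA^k(Y)\otimes K_k$, has weight $k$ and is compatible with all faces. One has $\xi_0=\one$ and
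\begin{equation}\label{Qxi}
\xi_{k+1}(\omega\alpha)=(-1)^k\,\Gamma\xi_k(\omega).
\end{equation}
\end{prop}

\begin{proof}
a) The fibers have dimension $p-1$. So modulo this ideal $\omega(l)$ is a relative logarithmic form of top degree with coefficients in the $k$-forms on $Y$, that is, an element of $\Omega_Y^k\otimes A^{p-1}$. The coefficient of $e_I$ in it is the iterated residue at the point $l_i=0$, $i\in I$. This residue is $(\iota_I\omega)(l)$, and at that point $l_j/l_{j'}=\pm\Delta_{I\cup j}/\Delta_{I\cup j'}$.

b) Only \eqref{Qxi} is not immediate from the definition. If $\phi=\sum\phi_Je_J\in A^p$, then $\xi_1(\phi)=(-1)^{p-1}\sum\phi_J\,d\log\Delta_J\otimes\omega_J$. For $\omega\in A^{p-1}$ we have $(\alpha\omega)_J=\alpha^J\langle\omega,\omega_J\rangle$, which gives the case $k=0$. In general, $\omega(l)-\sum\omega_a(l)\wedge\eta_a$ is congruent modulo $(k+2)$-forms on $Y$ to a sum $\sum\omega'_b(l)\wedge\eta'_b$ with $\omega'_b\in A^{p-2}$. Multiply on the right by $\alpha(l)$. The elements $\omega'_b\alpha$ vanish in $H$, and the case $k=0$ applies to the $\omega_a\alpha$.
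\end{proof}

\subsection{The motive of a configuration}
Now $F$ is arbitrary. Series in $K_0$ are understood weight by weight.

\begin{prop}\label{motive}
There are elements $\Omega(l)\in\fL(Y)\otimes K_0^+$, whose two factors have equal weights, natural in $Y$ and equivariant under permutations, such that
\begin{equation}\label{MC}
\delta\Omega+\Omega^2=0,\qquad a_i\Omega(l)=\Omega(a_il),\qquad b_i\Omega(l)=\Omega(b_il).
\end{equation}
For $p=1$ one has $\Omega=\sum f_i\otimes\alpha_i$. Over $\C$ the connection of the corresponding variation is given by \eqref{Gamma}.
\end{prop}

\begin{proof}
Let $R_j$ be the degree $j$ part of $R$. Let $\mathcal K$ be the Kummer extension of $\Q(0)$ by $R_1(1)$ on $U$ with class $\sum f_i\otimes\alpha_i$. Consider the logarithm motive $\Log={\rm Sym}^N\mathcal K$, see \cite{HK}. The map $R_1(1)\otimes\mathcal K\to R_1(1)\to\mathcal K$, extended as a derivation, makes $\gr\Log$ a free $R/R_{>N}$-module of rank one. The extension between the neighbouring pieces $R_j(j)$ and $R_{j+1}(j+1)$ is multiplication by $\sum f_i\otimes\alpha_i$.

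The Gysin triangles show, as in topology, that $\pi_*\Q$ is a Tate motive whose $\gr$ is the ring $\oplus_{a<p}A^a(-a)[-a]$. So the filtration of $\Log$ gives a spectral sequence converging to $\gr\pi_*\Log$, with first terms $A^a\otimes R_j$ and first differential $\pm\alpha$. The term $A^a\otimes R_j$ has Tate twist $j-a$. The higher differentials would change the twist, and therefore vanish. In a fixed cohomological degree different $j$ give different twists, so we get a canonical isomorphism
$$\gr^{p-1}\pi_*\Log(p-1)=H/H_{>N}.$$
Let $\Omega(l)$ be the matrix of the Lie algebra action on these spaces, as $N\to\infty$. It is $R$-linear, because $R_1$ acts by morphisms of motives.

Setting $\alpha_i=0$ is a morphism from $\Log$ to the restriction to $U$ of the logarithm motive of $b_il$. The Gysin triangle of the latter along $l_i=0$ induces on $\gr^{p-1}$ the sequence of Lemma~\ref{H}b), up to sign. The action of the Lie algebra commutes with all these maps. This means that $\Omega(l)$ has coefficients in $K_0$ and satisfies \eqref{MC}. For $p=1$ we have $U=Y$, and the formula for $\Omega$ is the Leibniz rule.

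In the Hodge realization $\Log$ is $\mathcal O_U\otimes R/R_{>N}$ with the connection $d+\alpha(l)$. The classes of the logarithmic forms from $A^{p-1}\otimes R_j$ lie in $F^{-j}\cap W_{-2j}$, so they give the splitting of \S\ref{lie}. The Gauss--Manin connection sends the class of $\omega(l)$ to that of $\alpha(l)\wedge\omega(l)$, which is $\Gamma\omega$ by Proposition~\ref{key}.
\end{proof}

Over $\C$ we denote by $P=P(l)$ the matrix \eqref{P} of this variation. Since $\log P$ is the image of $\Omega$ under the Lie period, $P$ takes values in $K_0$ and is compatible with the faces. For $p=1$ it equals $|l|^{-2\alpha}:=\prod|l_i|^{-2\alpha_i}$.

\subsection{The integrals}
For $\omega,\omega'\in A$ consider the integral along the fibers
$$I(\omega,\omega')=\int_{\PP(W)}|l|^{-2\alpha}\,\omega(l)\wedge\overline{\omega'(l)},$$
and extend it $R$-bilinearly. The integrand is regarded as a current, defined by analytic continuation in $\alpha$ in local coordinates in which the hyperplanes are $z_i=0$. Near $\alpha_i=0$ the only singular factor is $|z_i|^{-2\alpha_i-2}dz_i\wedge d\bar z_i$. It has a simple pole with residue $2\pi i\,\delta_{z_i=0}$. So $\alpha^{T\cap T'}I(\omega_T,\omega_{T'})$ is a smooth form on $Y$ which is holomorphic at $\alpha=0$, and we expand it in a power series. If $T\cap T'=\emptyset$, the integral converges absolutely near $\alpha=0$. For $p=2$ the next proposition should be compared with the work of Brown and Dupont \cite{BrD}.

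\begin{prop}\label{int}
Put $\kappa_p=(-1)^{\binom{p-1}2}(2\pi i)^{p-1}$. For $\omega\in A^{p-1+j}$ and $\omega'\in A^{p-1+k}$,
$$I(\omega,\omega')=(-1)^{j(p-1)}\kappa_p\,\big\langle\xi_j(\omega),\,P\,\overline{\xi_k(\omega')}\big\rangle,$$
where the forms on $Y$ are multiplied in the order written.
\end{prop}

\begin{proof}
A form whose holomorphic or antiholomorphic degree along the fibers is less than $p-1$ has integral zero. So Proposition~\ref{key}a) reduces the claim to the case $j=k=0$. We may take for $Y$ the variety of all generic $p\times(m+1)$ matrices. Stokes' formula survives analytic continuation and gives
$$dI(\omega,\omega')=-I(\alpha\omega,\omega')-(-1)^{\deg\omega}I(\omega,\alpha\omega').$$
Taking one argument of degree $p-2$, we see that $I$ descends to $H\times H$. Taking both of degree $p-1$, we get $dI(\omega,\omega')=-I(\Gamma\omega,\omega')-I(\omega,\bar\Gamma\omega')$.

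Define $X$ by $I(\omega,\omega')=\kappa_p\langle\omega,PX\omega'\rangle$. It is a series of homogeneous endomorphisms $X_w$ of $H$ over the fraction field, with $w$ bounded below. By \eqref{P} and the self-adjointness of $\Gamma$,
$$dX_{w+1}=\sum_J[\Gamma_J,X_w]\,d\log\bar\Delta_J .$$
If $X_w$ is constant, integration along a small loop around $\Delta_J=0$ gives $[\Gamma_J,X_w]=0$, and then $X_{w+1}$ is constant. So every $X_w$ is constant and commutes with all $\Gamma_J$. Therefore the elements $\omega_J$, which span $H$, are eigenvectors of $X_w$. If $|J\cap J'|=p-1$, then $\Gamma_{J'}\omega_J\ne0$, so the two eigenvalues agree. Thus $X$ is a scalar $c_{p,q}$.

For such $J$ and $J'$, both $\alpha^{J\cap J'}I(\omega_J,\omega_{J'})$ and $\alpha^{J\cap J'}\langle\omega_J,P\omega_{J'}\rangle$ are power series, and the second has constant term $\pm1$. So $c_{p,q}$ is a power series. Let $p\ge2$, $q\ge3$, and set $\alpha_m=0$. If we choose $m\notin J\cup J'$, we get $c_{p,q}|_{\alpha_m=0}=c_{p,q-1}$. If we choose $m\in J\cap J'$, the residue of $I$ is $(-1)^p2\pi i=\kappa_p/\kappa_{p-1}$ times the integral for $a_ml$, and Lemma~\ref{H}c) gives $c_{p,q}|_{\alpha_m=0}=c_{p-1,q}$. Hence $c_{p,q-1}=c_{p-1,q}$. Since $c_{1,q}=1$, all $c_{p,q}$ are equal to $1$.
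\end{proof}

\begin{thm}\label{forms}
For $1\le p\le n$,
$$\cL^\G_{n-p;n}=\frac{(-1)^{n-1+\binom p2}}2\sum_{j+k=n-p}(-1)^{j(p-1)}\,\beta\big(\xi_j,\,P\bar\xi_k\big).$$
\end{thm}

\begin{proof}
Expand the tensor $(e_1-e_0)\otimes\dots\otimes(e_m-e_{m-1})$. A monomial with a repeated index misses two indices, and is killed by $\Alt_{m+1}$. So the normalized alternation of this tensor is an antisymmetric tensor. Its image in $\Lambda^m$ is $\omega_S=\prod_i(e_i-e_0)$. Hence \eqref{rm} can be rewritten as
$$r_m(f_1,\dots,f_m)=\frac{(-1)^m}{(m+1)!}\Alt_{m+1}\sum_{s=1}^m\log|l_s/l_{s-1}|\;\omega_{[0,s-1]}(l)\wedge\overline{\omega_{[s,m]}(l)} .$$
The integral of the $s$-th term is $-\frac12D_sI(\omega_{[0,s-1]},\omega_{[s,m]})$. It vanishes unless $p\le s\le n$. Apply Proposition~\ref{int} with $j=s-p$ and $k=n-s$, and note that $m+1+\binom{p-1}2\equiv n-1+\binom p2$ modulo $2$.
\end{proof}

\section{The homomorphism from the bi-Grassmannian complex}

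\subsection{The setup}\label{setup}
We now work in $K$ modulo weights $>n$. Let $(\cD,d)$ be a commutative differential graded algebra, and let $\Omega(l)\in\cD^1\otimes K_0^+$ be any elements satisfying \eqref{MC}, with $d$ in place of $\delta$. Put
$$M=\bigoplus_l\cD\otimes K\otimes[l],$$
where $[l]$ runs over the basis of $B=B(Y)$. Define $M^+$ in the same way with $K^+$. We place $K_k$ in degree $-k$ and $[l]$ in degree $-m$. The sign rule is used throughout. Thus $Q$ and $h$ acquire the sign $(-1)^{\deg\eta}$ on $\eta\otimes v\otimes[l]$, and for $v\in K_k$
$$\partial(\eta\otimes v\otimes[l])=(-1)^{\deg\eta+k}\sum_i(-1)^i\,\eta\otimes\big(a_iv\otimes[a_il]+b_iv\otimes[b_il]\big).$$
By \eqref{MC} the operator $\nabla=d+\Omega+Q+\partial$ has square zero. For a homogeneous map $y:B\to M$ we write $[\nabla,y]=\nabla y-(-1)^{\deg y}y\partial$. The map $[l]\mapsto1\otimes\one\otimes[l]$ is again denoted by $\one$. Following the homological perturbation lemma, put
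\begin{equation}\label{gx}
g=\sum_{j\ge0}\big(-h(\Omega+\partial)\big)^jh,\qquad x=\sum_{j\ge0}\big(-h(\Omega+\partial)\big)^j\one=\one-g\,\Omega\one .
\end{equation}
These sums stop at $j=n$, because $h$ raises $k$ and $K_k$ has weights $\ge k$.

\begin{lem}\label{hpl}
One has $\nabla g+g\nabla=1$ on $M^+$, and $[\nabla,x]=0$.
\end{lem}

\begin{proof}
On $M^+$ the operator $E=\nabla h+h\nabla=1+(\Omega+\partial)h+h(\Omega+\partial)$ is unipotent and commutes with $\nabla$. Since $h^2=0$, we have $g=E^{-1}h$, which gives the first claim. Next, $[\nabla,\one]=\Omega\one$, so $[\nabla,\Omega\one]=0$. Therefore $[\nabla,g\Omega\one]=\Omega\one$.
\end{proof}

Put $\epsilon(p,j)=(-1)^{n-1+nj+\binom{p-1}2}$. Define maps $\tau,\rho_0:M\to\cD$, of degrees $2n$ and $2n-1$, by
$$\tau(\eta\otimes v\otimes[l])=\eta\,\tau(v),\qquad\rho_0(\eta\otimes v\otimes[l])=(-1)^{\deg\eta}\epsilon(p,0)\,\eta\,\beta(\one,v).$$
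The second formula applies when $q=n$ and $v\in K_{n-p}$, and $\rho_0=0$ otherwise. Lemma~\ref{betalem} with $u=\one$ says that
\begin{equation}\label{rho0}
\rho_0(Q+\partial)=\tau .
\end{equation}
Hence $\tau(Q+\partial)=0$. Also $\tau\Omega=0$, since $\Omega$ raises the degree in the $\alpha_i$. So $\tau\nabla=d\tau$.

Call an element of $M$ {\it balanced} if it is a sum of terms in which the degree of $\eta$ equals the weight of $v$. If $\Omega$ is of pure weight one, then the values of $x$ are balanced and $g$ preserves balanced elements.

\begin{lem}\label{bal}
Let $y:B\to M$ have balanced values. If $\deg y=0$, then $\rho_0y=0$. If $\deg y=-1$, then $\tau y=0$.
\end{lem}

\begin{proof}
The maps $\rho_0$ and $\tau$ vanish outside weight $n$, so they send balanced elements to $\cD^n$. But the value at $[l]$ has degree $2n-1-m<n$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Take $\cD=\Lambda^*\fL(Y)$ and the elements $\Omega$ of Proposition~\ref{motive}. We define
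\begin{equation}\label{Ln}
\LL_n=-\rho_0\,\Omega\,x=-\sum_{j=0}^{n-1}\rho_0\,\Omega\,\big(-h(\Omega+\partial)\big)^j\one .
\end{equation}
This is a polynomial of weight $n$ in the entries of the matrices $\Omega$. Its coefficients are rational numbers determined by \eqref{h} and \eqref{beta}. In particular $\LL_n$ is natural in $Y$. It is skew-symmetric, because $\rho_0$ is, and this property of a functional is preserved by composition with $h$, $\Omega$ and $\partial$.

By \eqref{rho0} and Lemma~\ref{hpl} we have $\tau x=\rho_0(\nabla-d-\Omega)x=\rho_0x\partial+d\rho_0x-\rho_0\Omega x$. Thus
\begin{equation}\label{Ltau}
\LL_n=\tau x-d\rho_0x-\rho_0x\partial .
\end{equation}
Since $d\tau x=\tau\nabla x=\tau x\partial$, it follows that $\delta\LL_n=\LL_n\partial$.

Finally, consider the subcomplex of $B$ with $(p,q)=(1,n)$. There $\partial=0$, and $\Omega=\sum f_i\otimes\alpha_i$ has weight one. Let $x'_k\in\cD^k\otimes K_k$ send $\omega\in A^k$ to its image under $e_i-e_0\mapsto f_i$. Then $x'=\sum x'_k$ is balanced and $Qx'_{k+1}=-\Omega x'_k$, so $\nabla x'=0$. Hence $x-x'=\nabla g(x-x')$. Lemma~\ref{bal} now gives $\tau x=\tau x'=f_1\wedge\dots\wedge f_n$ and $\rho_0x=0$. By \eqref{Ltau} the theorem is proved.\qed

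\section{Proof of Theorems \ref{T2} and \ref{T3}}

\subsection{The chain $C_n$}
Let $F=\C$. We apply \S\ref{setup} three times. For $\cD=\cA^*(Y)$ and $\Omega=\Gamma$ we get $\nabla_0,g_0,x_0$. For $\cD=\cA^*(Y)$ and $\Omega=-\bar\Gamma$ we get $\nabla_1,g_1,x_1$. For $\cD=\cA^*(Y\times[0,1])$ and $\Omega=\Theta$ we get a map $x_\Theta$, which restricts to $x_0$ and $x_1$ at the two ends. By \eqref{P}, $\nabla_0P=P\nabla_1$. Regard
$$\xi=\sum_k\xi_k,\qquad\tilde\xi=\sum_k(-1)^k\bar\xi_k$$
as maps $B\to M$ of degree zero. Their values are balanced, and Proposition~\ref{key}b) says that $[\nabla_0,\xi]=[\nabla_1,\tilde\xi]=0$.

Define $\rho:M\to\cA^*(Y)$ to be zero for $q>n$. For $q=n$ and $v\in K_k$ put
$$\rho(\eta\otimes v\otimes[l])=(-1)^{\deg\eta}\epsilon(p,j)\,\eta\wedge\beta(\xi_j,v),\qquad j=n-p-k,$$
with $\xi_j=0$ for $j<0$. The proof of Lemma~\ref{bal} applies to $\rho$ as well, so $\rho\xi=0$.

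\begin{lem}\label{rho}
a) On $M^+$ one has $\rho\nabla_0+d\rho=\tau$.

b) $\cL^\G[l]=\frac12(-1)^{m-n}\rho\big(P\tilde\xi[l]\big)$.
\end{lem}

\begin{proof}
a) The forms $\xi_j$ are closed, so $\rho d+d\rho=0$. It remains to evaluate $\rho(\Gamma+Q+\partial)$ on $1\otimes v\otimes[l]$, where $v\in K_k^+$. For $q>n$ the result is zero, by Lemma~\ref{betalem}b). Let $q=n$, $j=n-p-k+1$ and $c=(-1)^{p-1+k}\epsilon(p,j)$. By the self-adjointness of $\Gamma$ and by \eqref{Qxi}, the three terms are
$$c\,\beta(Q\xi_j,v),\qquad c\,(-1)^{p-1+k}\beta(\xi_j,Qv),\qquad-c\sum_i(-1)^i\beta(a_i\xi_j,a_iv).$$
Here $Q\xi_j$ means $\omega\mapsto\xi_j(\omega\alpha)$, and the last term is absent if $p=1$. By Lemma~\ref{betalem}a) the sum is zero unless $p=1$ and $j=0$. In that case $c=-1$ and the sum is $\tau(v)$.

b) For $q>n$ both sides vanish. For $q=n$ we have $m-n=p-1$ and
$$\rho(P\tilde\xi[l])=\sum_{j+k=n-p}(-1)^{jk}\epsilon(p,j)\,\beta(\xi_j,P\bar\xi_k).$$
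Since $nj+jk\equiv j(p-1)$ modulo $2$, the claim is Theorem~\ref{forms}.
\end{proof}

{\it Proof of Theorem \ref{T2}}. Define a map $z:B\to M^+$ of degree $-1$ by
\begin{equation}\label{z}
z=\int_0^1P^tx_\Theta+g_0(x_0-\xi)-Pg_1(x_1-\tilde\xi).
\end{equation}
By \eqref{Theta} and Lemma~\ref{hpl}, $[\nabla_0,P^tx_\Theta]=0$ on $Y\times[0,1]$. So Stokes' formula and Lemma~\ref{hpl} give
$$[\nabla_0,z]=(Px_1-x_0)+(x_0-\xi)-P(x_1-\tilde\xi)=P\tilde\xi-\xi .$$
We have $\tau P^t=\tau$, and by Lemma~\ref{bal} the map $\tau$ kills the last two terms of \eqref{z}. Therefore Lemma~\ref{rho}a) yields
$$\int_0^1\tau x_\Theta=\tau z=\rho P\tilde\xi+d(\rho z)-(\rho z)\partial .$$
Now apply $\theta$ to \eqref{Ltau} and integrate over $[0,1]$. The boundary terms $\rho_0x_0$ and $\rho_0x_1$ vanish by Lemma~\ref{bal}. We obtain
$$\int_0^1\theta\,\LL_n=\rho P\tilde\xi+dc-c\,\partial,\qquad c=\rho z+\int_0^1\rho_0x_\Theta .$$
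Evaluate at $[l]$ and multiply by $\frac12(-1)^{m-n}$. By \eqref{reg} the left hand side becomes $L^\G[l]$, and by Lemma~\ref{rho}b) the first term on the right becomes $\cL^\G[l]$. Both are $\R(n-1)$-valued. So $\cL^\G-L^\G=dC_n+C_n\partial$, where
\begin{equation}\label{Cn}
C_n[l]=\frac{(-1)^{m-n+1}}2\,\pi_n\Big(\rho z[l]+\int_0^1\rho_0x_\Theta[l]\Big).
\end{equation}

It remains to see that $C_n$ is of motivic origin. The matrix $P^t$ is a polynomial in $t$ and $P$ with rational coefficients, and $P$ is such a polynomial in $\log P$. By \eqref{P}, $\Theta$ is then such a polynomial in $t$, $dt$, $\log P$, $\Gamma$ and $\bar\Gamma$. Hence $c[l]$ is a polynomial over $\Q$, of total weight $n$, in the Lie periods of the entries of $\Omega(l)$ and in the forms $d\log(\Delta_J/\Delta_{J'})$ and their conjugates. The projection $\pi_n$ preserves this class of forms, since every Lie period is real or purely imaginary.\qed

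\subsection{The Grassmannian $n$-logarithm function}
Let $p=q=n$. For $v\in K_0$ put
\begin{equation}\label{gamma}
\gamma(v)=(-1)^{\binom{n-1}2}\beta(\one,v).
\end{equation}

{\it Proof of Theorem \ref{T3}a)}. On $\hG_n^n$ the element $\LL_n[l]$ has degree one, so only the term $j=0$ of \eqref{Ln} contributes. It equals $(-1)^{n-1}\gamma(\Omega)$. The $dt$-component of $\Theta$ is $\log P$, so $L_n^\G=\frac12\gamma(\log P)$. By Theorem~\ref{forms}, $\cL_n^\G=\frac12\gamma(P)$. By \eqref{P}, $\gamma((\log P)^j)$ lies in $\R(n-j)$. Since $\cL_n^\G$ lies in $\R(n-1)$, the even powers of $\log P$ drop out.\qed

\medskip
For $1\le s\le n$ put $J_s=[s,s+n-1]$ and $\Gamma_s=\Gamma_{J_s}$. The next lemma shows in particular that the variation $H$, framed by $\gamma$, has the symbol found in \cite{G6}, up to a rational factor.

\begin{lem}\label{symbol}
One has $\gamma(\Gamma_1\cdots\Gamma_n)=(-1)^{\binom{n-1}2}\big/\binom{2n-2}{n-1}$. The functional $\gamma$ vanishes on every product of $n$ operators $\Gamma_J$ which is not obtained from this one by permuting $S$.
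\end{lem}

\begin{proof}
We have $\langle\omega_J,\omega_{J'}\rangle=0$ unless $|J\cap J'|\ge n-1$. So along a nonzero product at most $2n-2$ indices enter or leave the set $J$. If exactly $2n-2$ do, the product is a permuted $\Gamma_1\cdots\Gamma_n$. Otherwise there are two indices which both lie in all of the sets or both in none. Their transposition fixes the product, and so $\gamma$ vanishes on it.

By \eqref{Gamma}, $v=\Gamma_1\cdots\Gamma_n$ sends $f$ to $(-1)^{n-1}\alpha^{[1,2n-1]}\langle\omega_{J_n},f\rangle\,\omega_{J_1}$. By \eqref{beta},
$$\beta(\one,v)=\frac1{n\binom{2n}n}\sum_{|T|=n}\Big(\sum_{i\in T'}\frac\partial{\partial\alpha_i}-\sum_{i\in T}\frac\partial{\partial\alpha_i}\Big)\,\sgn(T,T')\langle\omega_T,v\,\omega_{T'}\rangle,$$
where $T'=S\setminus T$. The nonzero values of $\sgn(T,T')\langle\omega_T,v\omega_{T'}\rangle$ are
$$\begin{array}{c|cccc}
T&[0,n-1]&[1,n]&[1,n-1]\cup b,\ \ b>n&[0,n]-a,\ \ 0<a<n\\ \hline
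\text{value}&\sum_{i\in T'}\alpha_i&-\sum_{i\in T}\alpha_i&-\alpha_b&\alpha_a
\end{array}$$
Their derivatives add up to $n+n+(n-1)+(n-1)=4n-2$. Finally, $(4n-2)/\big(n\binom{2n}n\big)=1/\binom{2n-2}{n-1}$.
\end{proof}

\begin{eg}
The weight one part of $\log P$ is $-2\sum\log|\Delta_J|\,\Gamma_J$. Indeed, this holds for $p=1$. For $p\ge2$, by induction, the difference of the two sides sends $A^{p-1}$ to elements $f\in H$ of degree one without residues. Such an $f$ is zero: for $p\ge3$ the coefficients of $\alpha f$ have degree two and are divisible by $\alpha^J$, and for $p=2$ the element $f$ is a multiple of $\alpha$. So for $n=3$ the correction term in Theorem~\ref{T3}a) is
$$\frac1{12}\cdot(-2)^3\cdot\Big(-\frac16\Big)\Alt_6\big(\log|\Delta_{123}|\log|\Delta_{234}|\log|\Delta_{345}|\big).$$
A cyclic shift of six indices is odd, so this is exactly the last term of \eqref{gz}. In particular our $L_3^\G$ is the function used in \cite{GZ}.
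\end{eg}

{\it Proof of Theorem \ref{T3}b)}. Suppose the contrary. Then there is a variation $V$ on $Y$, containing $H/H_{>n}$ as a direct summand, such that $\gamma(P_V)=\lambda(\log P_V)$. Here $\lambda$ is a linear functional on the endomorphisms of degree $n$ of $\gr V$, and $\gamma$ is applied to that summand.

Near a point $y_0$ we can write $P_V=\Phi P_0\Psi$. Here $P_0=P_V(y_0)$, the matrix $\Phi$ is the holomorphic solution of $d\Phi=-\Gamma_V\Phi$, the matrix $\Psi$ is antiholomorphic, and $\Phi(y_0)=\Psi(y_0)=1$. A real analytic identity persists when $y$ and $\bar y$ vary independently. So $\gamma(\Phi P_0)=\lambda(\log(\Phi P_0))$. By analytic continuation this holds for every $\Phi$ in the monodromy group, and hence in its Zariski closure.

This closure is $\exp\mathfrak g$, where $\mathfrak g$ is the graded Lie algebra generated by the coefficients of $\Gamma_V$. Indeed, it is a subgroup of the unipotent group $\exp\mathfrak g$, and it maps onto the abelianization because logarithmic $1$-forms inject into cohomology. Put $\Phi=\exp\sum c^wX_w$, where $X=\sum X_w\in\mathfrak g$, and take the coefficient of $c^n$. We get $\gamma(e^X)=\lambda(X)$. Hence $\gamma(X^3)=0$ for all $X$ in the Lie algebra generated by the $\Gamma_J$.

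Take $X=c_1\Gamma_1+c_2\Gamma_2+c_3[\Gamma_3,[\Gamma_4,\dots,\Gamma_n]]$. Since $\Gamma_s\Gamma_{s'}=0$ for $|s-s'|\ge2$, the coefficient of $c_1c_2c_3$ in $X^3$ is
$$\Gamma_1\cdots\Gamma_n+(-1)^{n-1}\Gamma_n\cdots\Gamma_1 .$$
The reversal of $[1,2n-1]$ has sign $(-1)^{n-1}$ and exchanges the two products. So the value of $\gamma$ on this coefficient is $2\gamma(\Gamma_1\cdots\Gamma_n)$, which is not zero by Lemma~\ref{symbol}. This is a contradiction.\qed

\section{Appendix: the dual functional equation}

Here we prove Theorem~\ref{T4}. For a finite set $S$ of indices, let $E$ be the $\Q$-vector space with basis $\Delta_{ij}=\Delta_{ji}$, $i\ne j$. Let $\iota$ be the odd derivation of $\Lambda^*E$ with $\iota\Delta_{ij}=1$. The units on $\hG_2^q\cong M_{0,q+2}\times\mathbb G_m^{q+1}$, modulo constants, span $E_0=E\cap\ker\iota$. Let $Z$ be the kernel of $d\log\wedge d\log$ on $\Lambda^2E_0$.

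For a quadruple $T$ with cross-ratio $y_T$ put $z_T=(1-y_T)\wedge y_T\in Z$. By Arnold's theorem \cite{A}, the $z_T$ with $T$ containing a fixed index form a basis of $Z$. The $z_T$ are skew-symmetric and satisfy the five-term relation. So $\omega_T\mapsto z_T$ is an isomorphism $A^3\cong Z$.

The operator $b=\sum(-1)^jb_j^*$ acts on skew-symmetric elements and adds one index. It commutes with $\iota$ and with the multiplication $\mu:Z\otimes\Lambda^kE\to\Lambda^{k+2}E$. Also $\iota$ commutes with $\mu$, when it acts on $Z\otimes\Lambda^kE$ through the second factor.

\begin{lem}\label{free}
For $k\ge1$ the skew-symmetric elements of $\Lambda^kE$ form an exact complex with respect to $b$. So do those of $Z\otimes\Lambda^kE$.
\end{lem}

\begin{proof}
Both spaces have a decomposition $\oplus_{T\subset S}\cF(T)$, natural for injections of sets $S$, in which $\cF(T)$ depends only on $T$. (In other words, they are induced FI-modules in the sense of \cite{CEF}.) For $\Lambda^kE$, sort the monomials by the set $T_0\neq\emptyset$ of indices occurring in them. For $Z\otimes\Lambda^kE$, use in addition $Z=\Lambda^3A^1$ and the decomposition $A^1(S)=A^1(T_0)\oplus\bigoplus_{i\notin T_0}\Q(e_i-\bar e)$, where $\bar e$ is the average of the $e_j$, $j\in T_0$.

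A skew-symmetric element has components only for $|S\setminus T|\le1$. The operator $b$ maps the skew-symmetric elements with $T=S$ isomorphically onto those with one more index and $|S\setminus T|=1$.
\end{proof}

Put $s_k=\sum_{i=0}^k(-1)^i\bigwedge_{j\ne i}\Delta_{ij}$. It is a skew-symmetric element of $\Lambda^kE$ on the indices $0,\dots,k$. A comparison of signs gives
$$\iota s_k=-bs_{k-1},\qquad\sum_i(-1)^ia_i^*(f_1\wedge\dots\wedge f_n)=\iota s_{n+1}.$$
In particular, by the case $n=2$ of Theorem~\ref{T1}, the nonzero element $\iota s_3$ spans the space $Z$ on four indices.

For $\chi\in\Lambda^kE$ on the indices $0,\dots,k$, substitute $\Delta_{ij}\mapsto(1-t)e_i+te_j$ for $i<j$. Let $\lambda(\chi)\in\Q[t]$ be the coefficient of $e_1\cdots e_k$ in the result.

\begin{lem}\label{lambda}
a) $\lambda\mu=0$.

b) If $\chi\in\Lambda^kE$ is an element on $k$ indices, then $\lambda(b\chi)=\lambda(\iota\chi)$.

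c) For $k\ge2$, $\lambda(s_k)=-t(1-t)\,w_{k-2}$, where $w_j=\sum_{i=0}^jt^i(1-t)^{j-i}$.
\end{lem}

\begin{proof}
a) For $a<b<c<d$ the substitution kills the cross-ratio $\Delta_{ac}\Delta_{bd}/\Delta_{ad}\Delta_{bc}$, and hence it kills $Z$.

b) The substitution commutes with $b$ and $\iota$. If it sends $\chi$ to $c\,e_0\cdots e_{k-1}$, then both sides are equal to $c$.

c) The term $i=0$ of $s_k$ gives $t^k$, and the term $i\ge1$ gives $-t^{k-i+1}(1-t)^{i-1}$.
\end{proof}

{\it Proof of Theorem \ref{T4}}. Suppose that $b\varphi=0$. After alternation we may assume that $\varphi$ is skew-symmetric. It lies in $\fL_2^{\mathcal H}\otimes\Lambda^{n-2}\fL_1^{\mathcal H}$. Apply $\delta$ to the first factor and reduce modulo constants. By the flatness of the connections we obtain an element $\varphi'\in Z\otimes\Lambda^{n-2}E$ with
$$b\varphi'=\iota\varphi'=0,\qquad\mu\varphi'=\iota s_{n+1}.$$
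Lemma~\ref{free} provides successively skew-symmetric elements $\psi_k\in Z\otimes\Lambda^{k-2}E$ on $k+1$ indices, $n\ge k\ge3$, such that $\varphi'=-b\psi_n$ and $\iota\psi_k=-b\psi_{k-1}$ for $k\ge4$. At the last step, $\iota\psi_3=c\,\iota s_3$ for some $c\in\Q$.

Put $s'_k=s_k-\mu\psi_k$ for $k\ge3$, and $s'_2=(1-c)s_2$. Then $bs'_n=0$ and $\iota s'_k=-bs'_{k-1}$ for $k\ge3$. Starting from $\chi_{n+1}=0$ and using Lemma~\ref{free} again, we find $\chi_k\in\Lambda^kE$ on $k$ indices with
$$s'_k+\iota\chi_{k+1}=b\chi_k,\qquad n\ge k\ge2 .$$
Here $\chi_2=0$, since $E$ is one-dimensional on two indices. Apply $\lambda$ and add these equalities. By Lemma~\ref{lambda}b) we get $\sum_k\lambda(s'_k)=0$. By parts a) and c) this means that
$$w_1+\dots+w_{n-2}=c-1 .$$
But $w_j(1)=1$, while $w_j(\frac12)=(j+1)/2^j$ equals $1$ for $j=1$ and is less than $1$ for $j\ge2$. So for $n\ge4$ the left hand side is not constant. This contradiction proves the theorem.\qed

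\end{document}
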